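\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1.} }{\hfill$\Box$\par\medskip}

\title{A Sharp Bound for Distinct Directions in $\mathbb{R}^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for all $n$ and $d$, the lines connecting $n$ points that
affinely span $\R^d$ have at least $(d-1)(n-d)-C$ distinct directions, where
$C$ is an absolute constant. This establishes the conjectured bound
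$(d-1)n-O(d^2)$ in full. When $d$ exceeds an absolute constant we obtain, for
every $n$, the bound $(d-1)(n-d)+1$. This is the exact minimum for every odd
$n\geq 2d+1$.
\end{abstract}

\section{Introduction}

How few directions can the connecting lines of $n$ points have? Scott
\cite{Sc} raised this question in 1970, for the plane and for $\R^3$. Ungar
\cite{Un} showed that $n$ noncollinear points in the plane determine at least
$2\lfloor n/2\rfloor$ directions. Pach, Pinchasi and Sharir \cite{PPS} showed
that $n\geq 6$ noncoplanar points in $\R^3$ determine at least $2n-5$
directions if $n$ is odd, which is sharp, and at least $2n-7$ if $n$ is even.

Call a set \emph{$d$-dimensional} if its affine span has dimension $d$. The
following conjecture has its origins in the work of Jamison \cite{Ja} and of
Blokhuis and Seress \cite{BS}; see \cite[page 272]{BMP} and
\cite[Conjecture 1.1]{AP}.

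\begin{conjecture}\label{conj}
The number of directions determined by a $d$-dimensional set of $n$ points is
at least $(d-1)n-O(d^2)$.
\end{conjecture}

The closest earlier result is due to Alon and Pinchasi \cite{AP}. They found
the correct order of magnitude by proving the lower bound $\frac1{48}dn-1$. We
prove the conjecture, with the best possible quadratic and linear terms in $d$.

\begin{theorem}\label{t:all}
There is an absolute constant $C$ such that for all $n>d\geq2$, every
$d$-dimensional set of $n$ points determines at least $(d-1)(n-d)-C$
directions.
\end{theorem}

In high dimension the constant can be removed.

\begin{theorem}\label{t:exact}
There is an absolute constant $d_1$ such that for all $n>d\geq d_1$, every
$d$-dimensional set of $n$ points determines at least $(d-1)(n-d)+1$
directions.
\end{theorem}

For $d=2$ and $d=3$ the expression $(d-1)(n-d)+1$ equals $n-1$ and $2n-5$, and
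the familiar extremal examples extend to every dimension. Take a regular
$2m$-gon ($m\geq2$) centered at the origin in the plane spanned by $e_1,e_2$,
and add the points $0,\pm e_3,\dots,\pm e_d$. These $n=2m+2d-3$ points
determine
\[
2m+(d-2)(2m+1)+(d-2)(d-3)=(d-1)(n-d)+1
\]
directions. Thus Theorem \ref{t:exact} is sharp for every odd $n\geq2d+1$.
Deleting the origin shows that for even $n\geq2d$ it is within $d-1$ of the
truth.

Throughout the paper $P$ is a $d$-dimensional set of $n$ points in $\R^d$, and
$D(P)$ is its set of directions, regarded as points of a projective space. The
\emph{deficit} of $P$ is the integer
\[
\delta(P)=(d-1)(n-d)+1-|D(P)|,
\]
and $\delta_d$ is the supremum of the deficits in dimension $d$. A
\emph{center} of $P$ is a point $o\in P$ such that every line through $o$
contains equally many points of $P$ on the two sides of $o$. Both theorems
follow from the next three statements.

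\begin{proposition}\label{p:center}
If $P$ has a center, then $\delta(P)\leq0$.
\end{proposition}

\begin{proposition}\label{p:high}
There is an absolute constant $d_0\geq 3$ with the following property. If
$d\geq d_0$, $|D(P)|\leq dn$, and $P$ has no center, then the projection $Q$
of $P$ along some direction in $D(P)$ satisfies $\delta(Q)>\delta(P)$.
\end{proposition}

\begin{proposition}\label{p:fixed}
For every $d\geq2$, the supremum $\delta_d$ is finite.
\end{proposition}

Indeed, a set with more than $dn$ directions has negative deficit, so the first
two propositions give $\delta_d\leq\max(0,\delta_{d-1}-1)$ for $d\geq d_0$. By
the third, there is an integer $C\geq0$ with $\delta_d\leq C$ for all $d<d_0$.
Then $\delta_d\leq C$ for all $d$, and $\delta_d\leq0$ for $d\geq d_0+C$.

The proofs in \cite{PPS} and \cite{AP} project centrally from a point of the
set. We do this only for sets with a center. Otherwise we project along a
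direction of the set, and count the directions that are lost. For Proposition
\ref{p:high}, which is the main step, we show that if no direction loses enough
then $P$ is far from concentrated on low-dimensional flats. Here, like Alon and
Pinchasi, we use the fractional Sylvester--Gallai theorem of Dvir, Saraf and
Wigderson \cite{DSW}. We then reach a contradiction by counting walks of length
three in an auxiliary graph. Proposition \ref{p:fixed} rests on Elekes's theorem
on rich lines in grids \cite{El} and on Freiman's theorem.

Section 2 treats sets with a center. Section 3 develops the estimates for
projections. Propositions \ref{p:high} and \ref{p:fixed} are proved in Sections
4 and 5, and Section 6 lists some consequences and open problems.

\section{Sets with a center}

We prove Proposition \ref{p:center} through a weighted statement that survives
central projection. Let $R$ be a finite subset of a real projective space. A
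projective line containing $j\geq2$ points of $R$ is cut by them into $j$ open
arcs, which we call \emph{gaps} of $R$.

\begin{lemma}\label{l:gaps}
Let $R$ be a finite set spanning the projective space of $\R^d$, $d\geq1$, with
positive integer weights $w_r$ of total $W$. Let $B$ be a finite multiset of
points outside $R$ such that every gap, with ends $r$ and $r'$ say, contains at
least $w_r+w_{r'}-1$ members of $B$. Then
\[
|R|+|B|\geq2(d-1)W-d(d-2).
\]
\end{lemma}

\begin{pf}
We use induction on $d$, the case $d=1$ being trivial. Fix $r_0\in R$, with
weight $w_0$ and spanning vector $z$. Let $R'$ be the set of lines joining $r_0$
to the other points of $R$. It is a spanning subset of the projective space of
$\R^d/\R z$, so $|R'|\geq d-1$. Give $L\in R'$ the total weight $w'_L$ of the
points of $R\setminus\{r_0\}$ on it. Let $B_0$ consist of the members of $B$ on
these lines, and let $B'$ be the projection from $r_0$ of the other members.
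Summing over the gaps on each line,
\begin{equation}\label{e:B0}
|R|+|B_0|\geq1+\sum_{L\in R'}(2w'_L+2w_0-1)
\geq1+|R'|+2(W-w_0)+2(d-1)(w_0-1).
\end{equation}

We check that $R'$ and $B'$ satisfy the hypothesis. A gap of $R'$ with ends
$L,L'$ is represented by the positive combinations of two vectors
$\rho,\rho'$. Represent the points of $R\setminus\{r_0\}$ on $L$ and $L'$ by
$\rho+a_iz$ and $\rho'+b_jz$, where $a_1<\dots<a_p$ and $b_1<\dots<b_q$. The
positive combinations of $\rho+a_iz$ and $\rho'+b_jz$ form a gap of $R$ that
projects onto the given gap. Let $(i,j)$ run along a monotone lattice path from
$(1,1)$ to $(p,q)$. The resulting $p+q-1$ gaps are pairwise disjoint, and each
of the $p+q$ points is an end of one of them. So together they contain at least
$(p+q-1)+(w'_L-p)+(w'_{L'}-q)=w'_L+w'_{L'}-1$ members of $B$, as required.

By induction $|R'|+|B'|\geq2(d-2)(W-w_0)-(d-1)(d-3)$. Combining this with
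\eqref{e:B0} gives the lemma.
\end{pf}

\begin{pf}[Proof of Proposition \ref{p:center}]
Place the center at the origin. Let $R$ be the set of directions of the nonzero
points of $P$, and let $w_r$ be the number of points on either open ray of $r$.
Then $2W=n-1$. Consider a gap with ends $r,r'$, formed by the positive
combinations of $\rho$ and $\rho'$. Two points $\alpha\rho$ and $-\beta\rho'$ of
$P$, with $\alpha,\beta>0$, determine a direction in this gap, and the ratio
$\alpha/\beta$ takes at least $w_r+w_{r'}-1$ values. Lemma \ref{l:gaps} with
$B=D(P)\setminus R$ gives $|D(P)|\geq(d-1)(n-1)-d(d-2)=(d-1)(n-d)+1$.
\end{pf}

We also need information on the case of equality in the planar theorem. Such
configurations were studied by Jamison, see \cite{Ja}. The first part of the
proof below is Ungar's argument \cite{Un}, which we repeat in order to read off
the center.

\begin{lemma}\label{l:plane}
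A noncollinear set $X$ of $N$ points in the plane has $|D(X)|\geq N-1$. If
equality holds, in which case we call $X$ \emph{critical}, then $X$ has a center
$o$ and every $v\in D(X)$ has the following properties.

\noindent{\bf 1.} If only one line of direction $v$ contains two or more points
of $X$, then this line passes through $o$. In particular it contains an odd
number of points of $X$, and there are points of $X$ on both sides of it.

\noindent{\bf 2.} If $v$ is determined by exactly two pairs, then the diagonals
of the trapezoid they form cross at $o$.
\end{lemma}

\begin{pf}
Order $X$ by a linear functional that rotates through a full turn. The order
changes in $2|D(X)|$ \emph{moves}, each of which reverses some disjoint blocks
of consecutive points. Any two points are tied exactly once in each half turn.
Put a barrier after position $\lfloor N/2\rfloor$. A move is \emph{crossing, of
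order $c\geq1$}, if one of its blocks has $c$ points on one side of the barrier
and at least $c$ on the other. In such a move exactly $2c$ points change sides.

Consider two consecutive crossing moves, with blocks $B,B'$ and orders $c,c'$.
They are less than a half turn apart, since otherwise all pairs separated by the
barrier would be tied simultaneously and $X$ would be collinear. Hence
$|B\cap B'|\leq1$, and no two points of $B$, or of $B'$, are tied between the
two moves. Take a side of the barrier with no point of $B\cap B'$, and count
positions away from the barrier. Just after the first move, the first $c$
positions hold points $b_1,\dots,b_c\in B$. Just before the second, the first
$c'$ positions hold points $b'_1,\dots,b'_{c'}\in B'$. In between, $b'_1$ passes
$b_c,\dots,b_1$, and then $b'_2,\dots,b'_{c'}$ pass $b_1$. This takes $c+c'-1$
different moves. Summing cyclically, we see that $2|D(X)|$ is at least the total
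number of changes of side.

A half turn reverses the order. So every point changes sides at least twice,
unless $N$ is odd and the point occupies the middle position at all times. Thus
$|D(X)|\geq N-1$, and equality requires such a point $o$. It is the middle point
of every block containing it, so it is a center.

Take $o$ as the origin. The proof of Proposition \ref{p:center} exhibits the
directions of $R$ and at least $w_r+w_{r'}-1$ directions in each gap, which
makes $2W=N-1$ directions. So in a critical set every direction in a gap is
determined by a point on the ray of $\rho$ and a point on the ray of $-\rho'$.
By symmetry it is also determined by two points on the opposite rays. A
direction in $R$, on the other hand, is determined by at least three points on a
line through $o$. Both properties follow.
\end{pf}

\section{Projecting along a direction}

Fix $v\in D(P)$ and call it \emph{vertical}. Let $\pi:\R^d\to\R^{d-1}$ be the
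projection along $v$, and let $Q=\pi(P)$. For $q\in Q$, let $x_q+1$ be the
number of points of $P$ above $q$. Put
\[
S=\{q\in Q:x_q>0\},\qquad x(F)=\sum_{q\in Q\cap F}x_q,\qquad k=x(Q)=n-|Q|.
\]
Note that $v$ is determined by at least $k$ pairs. For $u\in D(Q)$, let
$\lambda(u)+1$ be the number of directions of $P$ that project to $u$, and let
$\Lambda=\sum_u\lambda(u)$. Since $|D(P)|=|D(Q)|+\Lambda+1$, we have
\begin{equation}\label{e:gain}
\delta(Q)-\delta(P)=\Lambda-(|Q|-1)-(d-1)(k-2).
\end{equation}
This notation will always refer to the direction $v$ under discussion.

For $s\in S$, let $m_s(u)$ be the number of points of $Q\setminus\{s\}$ on the
line through $s$ with direction $u$. We call this line \emph{two-sided} if it
has points of $Q$ on both sides of $s$.

\begin{lemma}\label{l:line}
Let $s\in S$ and $m_s(u)>0$. Then $\lambda(u)\geq m_s(u)+\max(0,x_s-2)$. If the
line is not two-sided, then $\lambda(u)\geq m_s(u)+x_s-1$. In particular,
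$\Lambda\geq\sum_um_s(u)=|Q|-1$.
\end{lemma}

\begin{pf}
Let $X$ consist of all points of $P$ above $s$ and one point above each other
point of $Q$ on the line. Then $|X|=m_s(u)+x_s+1$ and
$\lambda(u)\geq|D(X)|-2$. Apply Lemma \ref{l:plane}, noting that by its part 1
the set $X$ can be critical only if $x_s\geq2$ and the line is two-sided.
\end{pf}

For a flat $G$, let $P/G$ be the set of flats $\aff(G\cup\{p\})$ with
$p\in P\setminus G$. We call them the \emph{pages} of $G$. For a flat
$F\subseteq\R^{d-1}$ we define $Q/F$ in the same way, so that
$|Q/F|=|P/\pi^{-1}(F)|$.

\begin{lemma}\label{l:pages}
If a flat $F$ meets $S$, then $\Lambda\geq|Q|-1+|Q/F|\,(x(F)-2)$.
\end{lemma}

\begin{pf}
By Lemma \ref{l:line}, the directions parallel to $F$ contribute at least
$|Q\cap F|-1$ to $\Lambda$. Any other direction is parallel to at most one page.
Fix a page, and let $T$ be the set of points of $Q\setminus F$ on it. It
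suffices to show that the directions parallel to this page and not to $F$
contribute at least $|T|+x(F)-2$.

Choose an origin in $F$, write the page as $F\times\R$, and identify the
direction of $(y,1)$ with $y$. The direction from $s\in F$ to $t=(y_t,h_t)\in T$
is then $\phi_t(s)=(y_t-s)/h_t$. Order the points of $S\cap F$, and these
directions, by a generic linear functional on $F$. Each $\phi_t$ preserves or
reverses the order, according to the sign of $h_t$. Let $s_0$ be a weighted
median of $S\cap F$. Thus, if $x_0=x_{s_0}$ and $k^-,k^+$ are the total weights
before and after $s_0$, then $|k^+-k^-|\leq x_0$.

Let $U_0=\{\phi_t(s_0):t\in T\}$, with least element $u^-$ and greatest element
$u^+$. We have $\sum_{u\in U_0}m_{s_0}(u)=|T|$. Also
$\lambda(\phi_t(s))\geq x_s$ for all $s\in S\cap F$ and $t\in T$, as one sees by
joining a point above $t$ to all the points above $s$. Taking $t$ with
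$\phi_t(s_0)=u^+$, we find that the directions greater than $u^+$ contribute at
least $\min(k^-,k^+)$. If the line through $s_0$ with direction $u^+$ is
two-sided, both signs of $h_t$ are available, and they contribute at least
$\max(k^-,k^+)$. The same applies to the directions smaller than $u^-$.

Suppose that one of these two lines is two-sided, or that $u^-=u^+$. Then the
directions outside $U_0$ contribute at least $k^-+k^+$; in the latter case use
the same $t$ at both ends. By Lemma \ref{l:line}, $U_0$ contributes at least
$|T|+x_0-2$, and we are done. Otherwise $U_0$ contributes at least
$|T|+2(x_0-1)$, and the total is at least
$|T|+2x_0-2+2\min(k^-,k^+)\geq|T|+x(F)-2$.
\end{pf}

The next two lemmas produce directions that are determined by few pairs.

\begin{lemma}\label{l:lift}
Let $\bar P$ be the image of $P$ under an affine map, and let
$\bar v\in D(\bar P)$. There is $v\in D(P)$, mapped to $\bar v$, such that
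distinct pairs of $P$ with direction $v$ have distinct images.
\end{lemma}

\begin{pf}
Let $z$ span $\bar v$. Among the vectors that are mapped to $z$ and span a
direction of $P$, let $y$ maximize a generic linear functional $\eta$, and let
$v$ be its direction. Suppose that $a,b\in P$ and $a-b=cy$ with $c>0$. By
maximality, $a$ maximizes $\eta$ among the points of $P$ with image $\bar a$,
and $b$ minimizes $\eta$ among those with image $\bar b$. So the images
determine $a$ and $b$.
\end{pf}

Given a flat $G$, let $p\mapsto\bar p$ be the projection along $G$ that sends
$G$ to the origin. The pages become lines through the origin, which span a space
of dimension $d-\dim G$. A \emph{short circuit} is a minimal linearly dependent
set of at most four pages. A page is \emph{free} if it belongs to no short
circuit. Thus, in a linear relation among at most four points of $\bar P$, the
terms lying on a free page sum to zero.

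\begin{lemma}\label{l:free}
Let $G_1,G_2$ be distinct free pages of $G$. There are
$a\in(P\cap G_1)\setminus G$ and $b\in(P\cap G_2)\setminus G$ such that at most
one other pair of $P$ has the direction of $ab$. Such a pair can be labeled
$a',b'$ so that $\bar a'=-\bar a$ and $\bar b'=-\bar b$.
\end{lemma}

\begin{pf}
Among the nonzero points of $\bar P$, let $y$ be farthest from the origin on
$\bar G_1$, and let $z$ be nearest to the origin on $\bar G_2$. As the two pages
are free, every pair of $\bar P$ with the direction of $y-z$ has the form
$\{cy,cz\}$. The choice of $y$ and $z$ forces $c=\pm1$. Now apply Lemma
\ref{l:lift}.
\end{pf}

\section{Distinct directions in high dimension}

In this section we prove Proposition \ref{p:high}. All implied constants here
are absolute, and $d$ is assumed to be sufficiently large. We use the following
two known results.

\begin{theorem}[Theorem 1.9 in \cite{DSW}]\label{t:DSW}
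Let $R$ be a set of $M$ points in a real affine or projective space, and let
$j>0$. Suppose that for each $r\in R$, at least $j$ other points of $R$ lie on
lines through $r$ that contain three or more points of $R$. Then $R$ spans a
flat of dimension at most $12M/j$.
\end{theorem}

\begin{theorem}[Szemer\'edi and Trotter \cite{ST}]\label{t:ST}
Given $N$ points in a real affine or projective space, there are
$O(N^2/r^3+N/r)$ lines containing at least $r\geq2$ of them. Consequently, the
lines containing between $K$ and $M$ of the points carry $O(N^2/K+NM)$ pairs.
\end{theorem}

We also need a form of the radial isotropic position of Barthe \cite{Ba} and
Forster \cite{Fo}, a tool applied to a related problem in \cite{DSW2}. We include
the short proof of this form. Given an inner product, call two nonzero vectors
$y,z$ \emph{close} if $|\cos(y,z)|\geq\frac1{10}$.

\begin{lemma}\label{l:scale}
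Let $Y$ be a finite set of nonzero vectors such that every linear subspace $V$
contains at most $M\dim V$ of them. Then there is an inner product for which
every nonzero vector is close to at most $200M$ members of $Y$.
\end{lemma}

\begin{pf}
Normalize the members of $Y$ to have length one, keeping multiplicities. For
symmetric matrices $A$ with eigenvalues $\mu_i\in(0,1]$, put
\[
\Phi(A)=\sum_{y\in Y}\log(y^TAy)-2M\log\det A.
\]
By the min-max principle there is $c=c(Y)\geq1$ such that whenever $j$ linearly
independent members of $Y$ satisfy $y^TAy\leq t$, at least $j$ eigenvalues are at
most $ct$. Hence $|\{y:y^TAy\leq t\}|\leq M|\{i:\mu_i\leq ct\}|$. Integrating
against $dt/t$ over $(0,1]$ gives $-\sum_y\log(y^TAy)\leq M\sum_i\log(c/\mu_i)$.
So $\Phi(A)\to\infty$ as $\det A\to0$, and $\Phi$ attains its minimum at some
$A$. For $z\neq0$ and small $t\geq0$ the matrix $A-t(Az)(Az)^T$ is admissible.
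Differentiating at $t=0$ gives
\[
\sum_{y\in Y}\frac{(y^TAz)^2}{y^TAy}\leq2M\,z^TAz.
\]
That is, $\sum_y\cos^2(y,z)\leq2M$ for the inner product defined by $A$.
\end{pf}

The lemma will be used together with the following observation.
\begin{itemize}
\item[$(*)$] If two or three vectors are pairwise not close, then they are
linearly independent, and every nonzero vector in their span is close to one of
them.
\end{itemize}
To see this, take unit vectors $y_i$ and $z=\sum c_iy_i$ with $|c_1|$ maximal.
Then $\|z\|\leq3|c_1|$ and $|\langle z,y_1\rangle|\geq0.8|c_1|$.

\medskip

Suppose now that $P$ is a counterexample to Proposition \ref{p:high}. So
$|D(P)|\leq dn$, there is no center, and by \eqref{e:gain} every $v\in D(P)$
satisfies
\begin{equation}\label{e:bad}
\Lambda\leq|Q|-1+(d-1)(k-2).
\end{equation}
By Lemma \ref{l:pages}, for every $v$ and every flat $F$ that meets $S$,
\begin{equation}\label{e:flat}
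|Q/F|\,(x(F)-2)\leq(d-1)(k-2).
\end{equation}
Lemma \ref{l:line} and \eqref{e:bad} rule out $k=1$. Call $v$ \emph{tight} if
$k=2$.

\begin{claim}\label{c:tight}
If $v$ is tight, then $S$ consists of two points $s,s'$, and
$\lambda(u)=m_s(u)=m_{s'}(u)$ for all $u\in D(Q)$. The two vertical pairs form a
trapezoid whose diagonals cross at a point of $P$.
\end{claim}

\begin{pf}
By Lemma \ref{l:line} and \eqref{e:bad}, $\lambda(u)=m_s(u)$ for all $s\in S$ and
all $u$. Take any line spanned by $Q$ that contains $S$, and let $u$ be its
direction. The $m_s(u)+3$ points of $P$ above it determine at most
$\lambda(u)+2$ directions, so they form a critical set. If $|S|=1$, Lemma
\ref{l:plane} shows that the middle one of the three points above $S$ is a center
of each of these sets. It is then a center of $P$, a contradiction. So $|S|=2$,
and part 2 of Lemma \ref{l:plane} applies.
\end{pf}

For a tight direction we denote the two pairs by $ab$ and $a'b'$, labeled so that
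the diagonals are $aa'$ and $bb'$. We write $o\in P$ for the crossing point of
the diagonals and $\Pi$ for the plane of the trapezoid.

\begin{claim}\label{c:rigid}
Let $v$ be tight, and let $T$ be the set of points of $P\setminus\Pi$ on one page
of $\Pi$.

\noindent{\bf 1.} If $T$ lies in a plane that meets $\Pi$ in a nonvertical line
$\ell$ through $a$, then $\ell$ is the line $aa'$.

\noindent{\bf 2.} Suppose that $o$ is the midpoint of $aa'$, and let $T_0$ be the
set of points of $T$ whose reflection in $o$ is not in $T$. If $T_0$ lies on a
line through $o$, then it is empty.
\end{claim}

\begin{pf}
Use affine coordinates $(y,z,h)$ on the page, in which $\Pi=\{h=0\}$ and the
$z$-axis is vertical. The direction from $(y,z,0)$ to $t=(y_t,z_t,h_t)\in T$ is
described by the pair $\big((y_t-y)/h_t,\,(z_t-z)/h_t\big)$, and its projection
by the first entry. Let the two vertical pairs lie at $y=y_1$ and $y=y_2$. Since
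$\pi$ is injective on $T$ and $m_s=m_{s'}$, we have an equality of multisets
\begin{equation}\label{e:multi}
\{(y_t-y_1)/h_t:t\in T\}=\{(y_t-y_2)/h_t:t\in T\}.
\end{equation}

For part 1, choose the coordinates so that $a=(0,0,0)$, $b=(0,1,0)$, $y_2=1$, and
the plane containing $T$ and $\ell$ is $z=0$. Then $b'=(1,\gamma_1,0)$ and
$a'=(1,\gamma_2,0)$ with $\gamma_1<\gamma_2$. Put $c_t=y_t/h_t$ and $r_t=-1/h_t$.
The direction from $(y,z,0)$ to $t$ is $(c_t+r_ty,\,r_tz)$, and \eqref{e:multi}
reads $\{c_t\}=\{c_t+r_t\}$. Let $u$ be the largest element of this multiset and
$m$ its multiplicity. The $m$ points with $c_t=u$ have distinct negative values
of $r_t$. Joined to $a$ and $b$ they give the directions $(u,0)$ and $(u,r_t)$.
As $\lambda(u)=m$, there are no other directions above $u$. The $m$ points with
$c_t+r_t=u$ have distinct positive values of $r_t$, and give the directions
$(u,\gamma_1r_t)$ and $(u,\gamma_2r_t)$. Hence $\gamma_2\leq0$. If $\gamma_2<0$,
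these directions have at least $m+1$ distinct negative second entries, which is
too many. So $\gamma_2=0$, that is, $a'\in\ell$.

For part 2, take $o$ as the origin, $y_1=1$ and $y_2=-1$. A pair $t,-t$
contributes equally to the two sides of \eqref{e:multi}, so \eqref{e:multi} also
holds for $T_0$. If $T_0$ is nonempty, take its line as the $h$-axis. Then
\eqref{e:multi} says that $T_0=-T_0$, contrary to the definition of $T_0$.
\end{pf}

\begin{claim}\label{c:dim}
If $v$ is not tight, then $\dim\aff S\geq(d-5)/4$.
\end{claim}

\begin{pf}
Let $F=\aff S$, $f=\dim F$ and $G=\pi^{-1}(F)$. Since $x(F)=k\geq3$, inequality
\eqref{e:flat} gives $|P/G|\leq d-1$. The pages of $G$ span a space of dimension
$d-1-f$, so the linear relations among them form a space of dimension
$\nu=|P/G|-(d-1-f)\leq f$. Choose short circuits one at a time, each containing a
page that is not in the earlier ones, for as long as possible. They give
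independent relations, so at most $4\nu$ pages lie in short circuits. Hence at
least $d-1-4f$ pages are free. If the claim fails, there are five free pages
$G_1,\dots,G_5$. We show that $P$ then has a center.

The direction obtained from Lemma \ref{l:free} for $G_1,G_2$ is determined by at
most two pairs, so it is tight. Its pairs $ab$ and $a'b'$ satisfy
$\bar a'=-\bar a$ and $\bar b'=-\bar b$, and therefore $a'-b'=b-a$. So they form
a parallelogram, and the common midpoint $o$ of $aa'$ and $bb'$ lies in
$P\cap G$. Take $o$ as the origin.

Let $t\in P\setminus(G_1\cup G_2)$. The vectors $\bar a,\bar b,\bar t$ are
independent. If $\alpha a+\beta b+\gamma t\in P$ with $\gamma\neq0$, then
$\alpha=\beta=0$, because $G_1$ and $G_2$ are free. So all points of
$P\setminus\Pi$ on the page of $\Pi$ through $t$ lie on the line $\R t$. Part 2
of Claim \ref{c:rigid} gives $-t\in P$.

Thus $P\setminus(G_1\cup G_2)$ is symmetric about $o$. Likewise,
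$P\setminus(G_3\cup G_4)$ is symmetric about a point $o'\in G$. Both reflections
preserve the finite nonempty set $(P\cap G_5)\setminus G$, so $o=o'$. Hence
$P\setminus G$ is symmetric about $o$.

Finally let $t\in P\cap G$, $t\neq o$. On the page of $\Pi$ through $t$, the set
$T_0$ is now known to lie in $G$, and hence on the line $\R t$. Again $-t\in P$.
So $P=-P$ and $o$ is a center, a contradiction.
\end{pf}

\begin{claim}\label{c:many}
Every flat $G$ of dimension at most $d/10$ has at least $d^2/100$ pages.
\end{claim}

\begin{pf}
Suppose not. Enlarging a flat does not increase its number of pages, so by adding
one dimension we may assume that $G$ contains a point $a\in P$. As long as there
is a flat $G'\supset G$ with $\dim G'\leq\dim G+2$ and $|P/G'|\leq|P/G|/2$,
replace $G$ by $G'$. This happens at most $2\log_2d$ times, so at the end
$\dim G\leq d/9$.

We first show that every $b\in P\setminus G$ is joined to some point of $P\cap G$
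in a direction that is not tight. We may assume that the direction of $ab$ is
tight, and use the notation $a',b',o,\Pi$ for it. Take $a$ as the origin and let
$G'=G+\Pi$. Since $|P/G'|>|P/G|/2$, some page of $G'$ contains only one page of
$G$ that is not inside $G'$. Write the latter as $G+\R t$, where
$t\in P\setminus G'$. The points of $P\setminus\Pi$ on $\Pi+\R t$ are outside
$G'$, so they lie in
\[
(G+\R t)\cap(\Pi+\R t)=(G\cap\Pi)+\R t.
\]
As $b\notin G$, the flat $G\cap\Pi$ is either $\{a\}$ or a nonvertical line. By
part 1 of Claim \ref{c:rigid}, every nonvertical line of $\Pi$ that contains it
equals $aa'$. So $G\cap\Pi$ is the line $aa'$, and $o\in G$. The direction of
$bo$ is not tight, by Claim \ref{c:tight}, since $b,o,b'$ are collinear.

Now project along $G$. Fix $b\in P\setminus G$ and a direction $v$ as just found,
so that $v$ is mapped to the direction of $\bar b$. By Claim \ref{c:dim}, the
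points in the pairs of direction $v$ span a flat of dimension at least
$(d-5)/4+1$. We can therefore choose $j\geq(d-5)/4-d/9\geq d/8$ such pairs
$p_iq_i$ with $\bar b,\bar p_1,\dots,\bar p_j$ linearly independent. Each
$\bar q_i-\bar p_i$ is a nonzero multiple of $\bar b$. Regarding $P/G$ as a
projective point set, we obtain $j$ distinct lines through the page of $b$, each
containing two further pages. This holds for every page, so by Theorem
\ref{t:DSW} the dimension of $P/G$ is at most $48|P/G|/d<d/2$. But this dimension
is $d-\dim G-1>d/2$.
\end{pf}

In particular $n\geq d^2/100$. Joining one point of each page of $G$, outside
$G$, to all of $P\cap G$ gives $|P/G|\cdot|P\cap G|$ distinct directions. So
\begin{equation}\label{e:poor}
|P\cap G|\leq100n/d\qquad\text{whenever }\dim G\leq d/10.
\end{equation}

\begin{claim}\label{c:typical}
There is $v\in D(P)$ with $|S|=\Omega(n/d)$ and $k=O(n/d)$.
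\end{claim}

\begin{pf}
By \eqref{e:poor}, Lemma \ref{l:scale} applies to the vectors $(p,1)$, $p\in P$,
with $M=100n/d$. (For subspaces of dimension above $d/10$ the hypothesis is
trivial.) Call a pair of points \emph{regular} if their vectors are not close and
their line contains at most $K$ points of $P$. By Theorem \ref{t:ST} and
\eqref{e:poor}, only $O(n^2/K+n^2/d)$ pairs are not regular. Fix an absolute
constant $K$ for which at least $n^2/4$ pairs are regular.

If a regular pair has the direction of a vector $z$, then by $(*)$ one of its two
vectors is close to $(z,0)$. So every direction has $O(n/d)$ regular pairs. Since
$|D(P)|\leq dn$, the directions with fewer than $n/(8d)$ regular pairs account
for at most $n^2/8$ of them. Hence $\Omega(dn)$ directions have at least $n/(8d)$
regular pairs, and each of these has $|S|\geq n/(8dK^2)$. The values of $k$ over
all directions sum to at most $\binom n2$, so one of them has $k=O(n/d)$.
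\end{pf}

\begin{pf}[Proof of Proposition \ref{p:high}]
Take $v$ as in Claim \ref{c:typical} and put $\sigma=|S|$. Then
$\sigma=\Omega(d)$, $k=O(\sigma)$ and $|Q|\geq n/2$, and \eqref{e:bad} gives
$\Lambda=O(n)$. We obtain a contradiction by showing that $\Lambda=\Omega(dn)$.

Let $U=\{(u,i):u\in D(Q),\ 1\leq i\leq\lambda(u)\}$, so that $|U|=\Lambda$. We
define a bipartite graph between $Q$ and $U$ with edges colored by $S$. On each
line $L$ spanned by $Q$, label the points of $Q$ by the residues modulo
$|Q\cap L|$. For $s\in S$ and $t\in Q\setminus\{s\}$, join $t$ to $(u,i)$ by an
edge of color $s$, where $u$ is the direction of the line $st$, and $i$ is the
least positive residue of the label of $t$ minus the label of $s$ on this line.
Here $1\leq i\leq m_s(u)\leq\lambda(u)$, by Lemma \ref{l:line}. Any two of $s$,
$t$ and $(u,i)$ determine the third. So the graph is simple and the coloring is
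proper.

The graph has $\sigma(|Q|-1)$ edges and $O(n)$ vertices, and hence a subgraph of
minimum degree $\Omega(\sigma)$. Take a vertex $t_0\in Q$ of this subgraph as the
origin of $\R^{d-1}$. There are $\Omega(\sigma^3)$ walks of length three from
$t_0$, and each is determined by its colors $(s_1,s_2,s_3)$.

By \eqref{e:flat} and Claim \ref{c:many}, a flat of dimension at most $d/10-1$
contains at most $2+100k/d=O(\sigma/d)$ points of $S$. So Lemma \ref{l:scale}
applies to the vectors of $S\setminus\{0\}$ with $M=O(\sigma/d)$, and we use the
inner product it provides. Discard the walks in which some $s_i$ is zero or two
of the $s_i$ are close. There are $O(\sigma^3/d)$ of these, so $\Omega(\sigma^3)$
walks remain.

Fix $(u,i)\in U$ and a vector $z$ spanning $u$, and consider a remaining walk
that ends at $(u,i)$. After two steps it is at a point $s_2+\alpha s_1$ with
$\alpha\neq0$. So $z$ is a nonzero multiple of $\alpha s_1+s_2-s_3$. By $(*)$,
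some $s_j$ is close to $z$. The component $z'$ of $z$ orthogonal to $s_j$ is
nonzero, since $s_1,s_2,s_3$ are independent and all three coefficients are
nonzero. By $(*)$ again, some $s_l$ is close to $z'$, and necessarily $l\neq j$.
Thus there are $O(\sigma/d)$ choices for $(j,s_j)$, and then $O(\sigma/d)$
choices for $(l,s_l)$. A walk of length three with given ends is determined by
the colors of any two of its edges. Hence $O(\sigma^2/d^2)$ remaining walks end
at $(u,i)$. It follows that $\Lambda=|U|=\Omega(d^2\sigma)=\Omega(dn)$, as
required.
\end{pf}

\section{Distinct directions in fixed dimension}

In this section we prove Proposition \ref{p:fixed}. We need two more known
results.

\begin{theorem}[Elekes \cite{El}; see also Theorem 2.3 in \cite{PRRW}]\label{t:El}
For every $c>0$ there is $c'>0$ with the following property. If $X\subset\R$ has
at most $N$ elements, and at least $cN$ lines, none horizontal or vertical, each
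contain at least $cN$ points of $X\times X$, then at least $c'N$ of these lines
are parallel or at least $c'N$ are concurrent.
\end{theorem}

\begin{theorem}[Balog and Szemer\'edi \cite{BSz}, Freiman \cite{Fr}; see
\cite{TV}]\label{t:BSF}
Let $B\subset\R^d$ be a finite set in which $b_1+b_2=b_3+b_4$ has at least
$c|B|^3$ solutions. Then $\Omega_c(|B|)$ points of $B$ lie in a progression
$\{z_0+\sum_{i=1}^rn_iz_i: n_i\in\mathbb Z,\ 0\leq n_i<N_i\}$ with $r=O_c(1)$ and
$N_1\cdots N_r=O_c(|B|)$.
\end{theorem}

The second theorem will let us cover most of $P$ by few parallel lines. Coverings
of this kind also play a central role in the work of Conlon and Lim \cite{CL} on
difference sets.

We argue by induction on $d$. The cases $d=2$ and $d=3$ are the theorems of Ungar
and of Pach, Pinchasi and Sharir stated in the introduction. Let $d\geq4$ and
$\delta_{d-1}<\infty$, and suppose that there is a sequence of $d$-dimensional
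sets $P$ with $\delta(P)\to\infty$. Asymptotic notation refers to this sequence,
implied constants may depend on $d$, and we pass to subsequences freely. We have
$n\to\infty$ and $|D(P)|\leq(d-1)n$. By \eqref{e:gain} and Lemma \ref{l:line},
$\delta(P)\leq\delta_{d-1}+(d-1)k$ for every $v\in D(P)$. Together with Lemma
\ref{l:lift} this gives the following.
\begin{itemize}
\item[$(**)$] Neither $P$ nor any affine image of $P$ has a direction that is
determined by only $O(1)$ pairs. In particular, $P$ is not covered by $O(1)$
parallel hyperplanes.
\end{itemize}

\begin{claim}\label{c:lines}
Every line contains $o(n)$ points of $P$, and every plane contains at most
$(1-\frac1{2d})n$.
\end{claim}

\begin{pf}
Suppose that a line $\ell$ contains $\Omega(n)$ points. Since
$|P/\ell|\cdot|P\cap\ell|\leq|D(P)|$, it has $O(1)$ pages. The projection
$\bar P$ along $\ell$ therefore lies on $O(1)$ lines through $0\in\bar P$, and it
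spans $\R^{d-1}$, where $d-1\geq3$. We may assume that each of these lines is
either \emph{short}, with $O(1)$ points of $\bar P$, or \emph{long}, with a
number of points that tends to infinity. In any given direction, only $O(1)$
pairs involve a nonzero point of a short line.

If the long lines lie in a plane through $0$, the direction of a point of
$\bar P$ outside this plane contradicts $(**)$. Otherwise, by the
Sylvester--Gallai theorem, some plane $E$ contains exactly two long lines $L_1$
and $L_2$. Let $q$ be a nonzero point of $\bar P\cap L_2$ nearest to $0$, and
list $\bar P\cap L_1$ as $p_1,p_2,\dots$ in nonincreasing order of distance from
$0$. Every other plane spanned by two long lines shares at most one direction
with $E$. So for some $i=O(1)$, the direction of $p_i-q$ belongs to none of these
planes. The pairs on long lines with this direction have the form $\{cp_i,cq\}$
with $|c|\geq1$, and there are at most $i+1$ of them. This again contradicts
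$(**)$.

Now let a plane $G$ contain $m>(1-\frac1{2d})n$ points. They are not collinear,
so $(d-1)n\geq|D(P)|\geq m-1+m|P/G|$, which gives $|P/G|\leq d-2$. The pages span
a space of dimension $d-2\geq2$, so they are independent and hence free. Lemma
\ref{l:free} now contradicts $(**)$.
\end{pf}

Put $\eps=1/100$.

\begin{claim}\label{c:trans}
There are sets $B,U\subset\R^d$ with $|B|=\Theta(n)$ and $|U|=O(n)$ such that
$|(P+c)\cap U|\geq(1-\eps)n$ for every $c\in B$.
\end{claim}

\begin{pf}
Let $K_0,K,\gamma$ be positive constants, to be chosen. For a noncollinear
ordered triple $(a,b,t)$ in $P$, let $\mu$ be the number of directions of $P$
parallel to its plane. Call the triple \emph{light} if $\mu\leq K$. Call a plane
\emph{large} if it contains at least $\gamma n$ points of $P$. We bound the
number of triples that are neither light nor in a large plane, using Theorem
\ref{t:ST} with implied constants that depend only on $d$.

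By Claim \ref{c:lines}, there are $O(n^3/K_0)+o(n^3)$ triples that are collinear
or in which the line $ab$ or the line $at$ has more than $K_0$ points of $P$.
Among the other triples, at most $K_0^2n$ have given directions $ab$ and $at$. So
Theorem \ref{t:ST}, applied to the point set $D(P)$, shows that
$O(K_0^2(1/K+\gamma)n^3)$ of them have $K<\mu\leq\gamma n$. It also shows that
only $O(1/\gamma)$ parallel classes of planes have $\mu>\gamma n$. The planes of
one class that are not large contain at most $\gamma^2n^3$ triples. Choosing
first $K_0$, and then $K$ and $1/\gamma$, sufficiently large, we find that all
but $\eps n^3/(8d)$ triples are light or lie in a large plane.

Two planes share $o(n)$ points of $P$. So there are $O(1)$ large planes, and
their sizes sum to at most $(1+o(1))n$. By Claim \ref{c:lines}, at least
$n^2/(3d)$ ordered pairs $(a,b)$ lie in no large plane. All but $n^2/(8d)$ of
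these extend to at least $(1-\eps)n$ light triples $(a,b,t)$. Among the pairs
that do, choose $\Omega(n)$ with a common direction, spanned by $z$ say.

For each chosen pair, let $\psi(p)=rp+c$, with $r\in\R\setminus\{0\}$, be the map
with $\psi(a)=0$ and $\psi(b)=z$. These maps are distinct. If $(a,b,t)$ is light,
then $\psi(t)$ is determined by the directions of $at$ and $bt$. There are at
most $dn$ choices for the first of these, and then at most $K$ for the second. So
there is a set $U$ of size $O(n)$ into which each $\psi$ maps at least
$(1-\eps)n$ points of $P$.

Let $\eta$ be a generic linear functional, and apply Theorem \ref{t:El} to
$X=\eta(P\cup U)$ and the lines with slope $r$ and intercept $\eta(c)$. Suppose
that $\Omega(n)$ of them are concurrent. Their slopes are distinct and the points
$(r,\eta(c))$ are collinear, so by genericity the points $(r,c)\in\R^{d+1}$ are
collinear. This means that the corresponding maps all send one point $p^*$ to one
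point $y^*$. Choose $y\in\{0,z\}$ with $y\neq y^*$. Then the points
$\psi^{-1}(y)=p^*+(y-y^*)/r$ are $\Omega(n)$ distinct collinear points of $P$,
contrary to Claim \ref{c:lines}. Hence $\Omega(n)$ of the maps have the same $r$.
Let $B\subseteq-P$ consist of their vectors $c/r$, and replace $U$ by $r^{-1}U$.
\end{pf}

\begin{claim}\label{c:hyper}
Every hyperplane contains fewer than $2\eps n$ points of $P$.
\end{claim}

\begin{pf}
Suppose that $H=\{h=0\}$ contains at least $2\eps n$ points, where $h$ is an
affine function. Let $Y$ be the set of vectors $(t-p)/h(t)$ with $p\in P\cap H$
and $t\in P\setminus H$. It lies in a hyperplane that misses the origin, so
$|Y|\leq|D(P)|=O(n)$. For $t\in P\setminus H$ and $c\in B$, the map
$y\mapsto(t+c-y)/h(t)$ sends at least $\eps n$ points of $U$ into $Y$, namely
those of the form $p+c$ with $p\in P\cap H$. If $h$ takes $j$ nonzero values on
$P$, there are at least $j|B|$ distinct such maps. A generic linear functional
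$\eta$ turns them into distinct lines, each containing at least $\eps n$ of the
$O(n^2)$ points of $\eta(U)\times\eta(Y)$. By Theorem \ref{t:ST}, $j|B|=O(n)$. So
$j=O(1)$, contrary to $(**)$.
\end{pf}

\begin{claim}\label{c:long}
There is $v\in D(P)$ with $k\geq(1-3\eps)n$.
\end{claim}

\begin{pf}
Let $r_P(y)$ and $r_B(y)$ count the representations of $y$ as a difference in $P$
and in $B$. By Claim \ref{c:trans} and the Cauchy--Schwarz inequality, the number
$\sum_yr_P(y)r_B(y)$ of solutions of $p+c=p'+c'$ is $\Omega(n^3)$. As
$\sum_yr_P(y)^2\leq n^3$, a second application gives
$\sum_yr_B(y)^2=\Omega(n^3)$, so Theorem \ref{t:BSF} applies. The largest $N_i$
tends to infinity, and the progression is covered by $O(n/N_i)$ lines. Hence $B$
has a collinear subset $B'$ with $|B'|\to\infty$. Let $v$ be its direction.

For all but at most $2\eps n$ points $p\in P$, at least half of $p+B'$ lies in
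$U$. Such points lie on at most $2|U|/|B'|=o(n)$ lines of direction $v$. So the
projection of $P$ along $v$ has at most $3\eps n$ points.
\end{pf}

\begin{pf}[Proof of Proposition \ref{p:fixed}]
Take $v$ as in Claim \ref{c:long}, and for $j\geq1$ let
$S_j=\{q\in Q:x_q\geq j\}$. Then $\sum_j|S_j|=k$, and by Claim \ref{c:lines} only
$o(n)$ of the $S_j$ are nonempty. Two vertical lines with at least $j+1$ points
each are joined in at least $2j+1$ directions. So $\lambda(u)\geq2j$ whenever
$u\in D(S_j)$, and therefore $\Lambda\geq2\sum_j|D(S_j)|$.

The sets $S_j$ are nested, so those that do not span $\R^{d-1}$ lie in a common
hyperplane. By Claim \ref{c:hyper} their sizes sum to less than $2\eps n$. Each
of the others satisfies $|D(S_j)|\geq(d-2)|S_j|-O(1)$, because
$\delta_{d-1}<\infty$. Hence
\[
(d-1)n\geq|D(P)|\geq\Lambda\geq2(d-2)(1-5\eps)n-o(n)=1.9(d-2)n-o(n).
\]
This is impossible for $d\geq4$.
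\end{pf}

This completes the proofs of Theorems \ref{t:all} and \ref{t:exact}.

\section{Concluding remarks and open problems}

\begin{itemize}
\item
We expect the bound $(d-1)(n-d)+1$ to hold in every dimension. For $3\leq d<d_1$
we have proved it for sets with a center, but for general sets only up to the
constant $C$. The compactness argument of Section 5 does not give numerical
values for $C$ or $d_1$.

\item
For $d\geq d_1$ and even $n\geq2d$, the minimum number of directions lies between
$(d-1)(n-d)+1$ and $(d-1)(n-d)+d$. Ungar's theorem suggests that the larger value
is the correct one.

\item
Alon and Pinchasi \cite[Section 4]{AP} observed that Conjecture \ref{conj}
implies a lower bound of $(d-1-o(1))n$ for the number of distinct distances in a
$d$-dimensional set of $n$ points, for all norms on $\R^d$ outside a meagre set.
By Theorem \ref{t:all} their deduction is now unconditional.

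\item
Since $|P-P|\geq2|D(P)|+1$, Theorem \ref{t:exact} gives
$|P-P|\geq2(d-1)(n-d)+3$ for all $n>d\geq d_1$. Conlon and Lim \cite{CL} proved
the sharp bound $(2d-2+\frac1{d-1})n-(2d^2-4d+3)$ when $n$ is sufficiently large
in terms of $d$. It would be interesting to know whether the methods of Section 4
can remove that assumption.
\end{itemize}

\end{document}
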